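\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem*{model}{The model}
\newcommand{\md}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\tn}{\widetilde\nabla}

\begin{document}
\title[From Newton to Landau]{From Newton's laws to the Landau--Coulomb equation through polynomially many collisions}
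\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the spatially homogeneous Landau--Coulomb equation, with its Coulomb logarithm, from Newton's equations under power-law scalings. The system consists of $N$ particles on the flat torus, interacting through a Coulomb potential of strength $\alpha$ cut off at distance $\eps$. Only the initial data are random, and they need not be close to equilibrium. If $\alpha$ is a small negative power of $N$ and $\eps$ a large one, the empirical velocity distribution converges to the classical solution on every kinetic time interval. The main step is a proof of Boltzmann's collision-number assumption over a number of mean free times that is a power of $N$. It combines shadowing, a Fourier restriction estimate, and an upper bound for the probability of each collision history.
\end{abstract}

\maketitle
\tableofcontents

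\section{Introduction}

The velocity distribution of a uniform plasma is described by the equation
\begin{equation}\label{eq:Landau}
\partial_tf_t(v)=\nabla_v\cdot\int_{\R^3}a(v-w)(\nabla_v-\nabla_w)\big(f_t(v)f_t(w)\big)\md w,
\qquad a(z)=\frac{I-\hat z\otimes\hat z}{|z|},
\end{equation}
where $\hat z=z/|z|$. Landau \cite{Landau} obtained it by cutting off the Coulomb force at the screening length and adding up many small deflections, which he treated as independent. By the theorem of Guillen and Silvestre \cite{GS}, its smooth solutions are global.

In Kac's program \cite{Kac}, this independence is built into a stochastic particle system. For \eqref{eq:Landau} the program has been carried out by Feng and Wang \cite{FW1,FW2}, by Tabary \cite{Ta1}, and, starting from random binary collisions, by Du \cite{Du}. These works leave open whether deterministic mechanics produces the independence.

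The obstacle is the number of collisions. If a typical deflection has size $\alpha$, a particle needs about $\alpha^{-2}$ encounters to change its velocity appreciably. When $\alpha$ is a power of the particle number, one must therefore follow the gas for polynomially many mean free times. After only logarithmically many, the collision ancestry of one particle is expected to contain the whole gas, so independence can no longer come from disjoint ancestries. We show that in a sufficiently dilute gas it comes from the instability of the collisions.

\begin{model}
Let $N$ particles of unit mass move on $\R^3/\Z^3$ according to
\begin{equation}\label{eq:Newton}
\dot x_i=v_i,\qquad \dot v_i=-\sum_{j\ne i}\nabla\mathcal U(x_i-x_j),\qquad
\mathcal U(x)=\alpha\Big(\frac{\eps}{|x|}-1\Big)_+ .
\end{equation}
At time $0$ the $(x_i,v_i)$ are independent with law $f_0(v)\md x\md v$. We call the motion \emph{binary} if it starts with free flight and consists of free flights and finitely many two-body encounters, each entered transversally. A binary motion is determined by its initial state. Put
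\[
\mu^N_t=\frac1N\sum_i\delta_{v_i(t)},\qquad t_0=\frac1{N\eps^2},\qquad t_*=\frac{t_0}{2\pi\alpha^2\log(1/\alpha)} .
\]
Here $t_0$ is the order of the mean free time, and $t_*$ is Landau's relaxation time for the squared charge $\alpha\eps$ and the Coulomb logarithm $\log(1/\alpha)$.
\end{model}

\begin{theorem}\label{thm:main}
Let $f_0$ be a probability density lying between two positive multiples of one centered Maxwellian. Assume that $\log f_0\in C^3$, with derivatives of polynomial growth. Let $f$ be the classical solution of \eqref{eq:Landau} with datum $f_0$. There are $\kappa_0,A_0>0$, depending only on $f_0$, with the following property. Let $N\to\infty$ with
\[
\alpha\to0,\qquad \alpha\ge N^{-\kappa_0},\qquad \exp(-N^{\kappa_0})\le\eps\le N^{-A_0}.
\]
Then, for every $T>0$, the motion \eqref{eq:Newton} is binary on $[0,Tt_*]$ with probability tending to one, and
\[
\sup_{0\le t\le T}W_2\big(\mu^N_{tt_*},f_t\big)\longrightarrow0\quad\text{in probability.}
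\]
\end{theorem}

By exchangeability, any fixed number of velocities are asymptotically independent with law $f_t$. The theorem covers every power law $\alpha=N^{-p}$, $\eps=N^{-q}$ with $0<p\le\kappa_0$ and $q\ge A_0$.

It rests on a quantitative form of Boltzmann's collision-number assumption. For velocities $v,w$ and $e\in\Sph$, write $u=v-w$ and $v',w'=(v+w\pm|u|e)/2$. The collision kernel of $\mathcal U$ is
\begin{equation}\label{eq:B}
B_\alpha(u,e)=\frac{|u|\,k^2}{4\big(k^2+(1-k^2)S\big)^2},\qquad k=\frac{2\alpha}{2\alpha+|u|^2},\qquad S=\frac{|e-\hat u|^2}4 .
\end{equation}

\begin{theorem}\label{thm:chaos}
Let $f_0$ be a Lipschitz probability density with finite fourth moment. There are $\kappa,A_0>0$ such that the following holds for large $N$, whenever $N^{-\kappa}\le\alpha\le1$ and $\exp(-N^\kappa)\le\eps\le N^{-A_0}$. Let $\psi(v,w,v',w')$ be symmetric in the two particles, bounded by $1$, $N^\kappa$-Lipschitz, and constant on $\{|v|^2+|w|^2\ge N^{2\kappa}\}$. With probability at least $1-N^{-\kappa}$, the motion is binary on $[0,N^\kappa t_0]$, at most two encounters are in progress at any instant, and
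\[
\sup_{t\le N^\kappa}\bigg|\frac1N\sum_{\substack{\text{encounters}\\ \text{before }tt_0}}\psi
-\frac12\int_0^t\iiint\psi\,B_\alpha(v-w,e)\md e\,\mu^N_{st_0}(\mathrm dv)\,\mu^N_{st_0}(\mathrm dw)\md s\bigg|\le N^{-\kappa}.
\]
\end{theorem}

\begin{remark}[The regime]
We have $N\eps^2\to0$, so a particle crosses the torus many times between encounters. The theorems concern the homogeneous equation. They do not cover the Boltzmann--Grad scaling $N\eps^2=1$, or the dense weak-coupling scaling $N=\eps^{-3}$, $\alpha=\eps^{1/2}$ of \cite{BPS}. We have not optimized the exponents.
\end{remark}

\subsection{Relation to existing works}

\textbf{Low-density limits.}
Lanford \cite{Lanford} derived the Boltzmann equation for a fraction of a mean free time. Deng, Hani and Ma \cite{DHM1,DHM2} reached the lifespan of a regular solution for hard spheres, and their estimates let the number of mean free times grow like a power of $\log|\log\eps|$. Long-time results for short-range potentials are in \cite{DJW,OA}. These theorems treat denser and inhomogeneous gases, but combining them with a grazing limit would require $\alpha$ to vanish extremely slowly. Under power-law scalings, Theorem~\ref{thm:chaos} reaches $\eps^{-c}$ mean free times for some $c>0$.

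\textbf{The Landau equation from mechanics.}
Linear equations have been derived for a particle in a random medium \cite{KP,DR} or in a free gas \cite{BL}. Le Bihan \cite{LB} derived the linearized Landau equation for fluctuations of an interacting gas at equilibrium. For the nonlinear equation there are a consistency result \cite{BPS} and a derivation from a truncated hierarchy \cite{VW}. We know of no earlier derivation of the nonlinear equation from Hamiltonian dynamics under a power-law scaling.

\textbf{Grazing limits.}
Our last step follows Villani's construction of H-solutions \cite{Vi}; see \cite{AV} for the Coulomb logarithm. It ends with Tabary's weak--strong uniqueness theorem \cite{Ta2}.

\subsection{Proof strategy}

We first perturb the outgoing direction of each collision by a random angle $\theta=N^{-C}$. The perturbed trajectory is shadowed by a Newtonian one, and the shadowing map almost preserves the law of the initial data. It therefore suffices to study the perturbed process. Using shadowing in this way is classical in hyperbolic dynamics \cite{Ki}, and we continue trajectories from point collisions as in \cite{Bo}. The polynomial bounds that we need come from the convexity of the free action.

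A new direction spreads the position of a particle over the whole torus. The difficulty is that its earlier collisions and non-collisions confine the direction to a very rough set. A restriction estimate beyond the Stein--Tomas exponent shows that an \emph{arbitrary} set of directions meets most other trajectories at the correct rate. In the language of \cite{CG}, the collision event is a two-source extractor.

We then prescribe a coarse collision history. Once it is prescribed, the constraints on each direction can be imposed one at a time. This bounds the probability of the history by its Poisson value, up to a factor $\exp(N^{1-c})$. Exponential weights, as in \cite{LW}, make the bound uniform over the unknown locations of the collisions. Summing over histories gives Theorem~\ref{thm:chaos}.

\smallskip
\emph{Layout of the paper.}
Section~\ref{sec:lines} defines the perturbed process and Section~\ref{sec:equi} contains the Fourier estimates. Shadowing is proved in Section~\ref{sec:shadow}, Theorem~\ref{thm:chaos} in Section~\ref{sec:hist}, and Theorem~\ref{thm:main} in Section~\ref{sec:Landau}.

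\section{The line process}\label{sec:lines}

Until Section~\ref{sec:Landau} we assume the hypotheses of Theorem~\ref{thm:chaos}. Constants $C,c$ depend only on $f_0$, the exponent $\kappa$ is small, and $N$ is large. We write $\jb v=(1+|v|^2)^{1/2}$.

\subsection{Two-body scattering}

\begin{lemma}\label{lem:scat}
Take the range of the potential as the unit of length. Suppose that the relative position of two particles comes in along $y=b+tu$, with $b\perp u$ and $|b|<1$. Then it goes out along $y=b^++t|u|e$, where $e$ is the mirror image of $\hat u$ in the plane orthogonal to
\begin{equation}\label{eq:normal}
b-k\sqrt{1-|b|^2}\,\hat u .
\end{equation}
The encounter takes place within $|t|\le4/|u|$, and $|b^+|\le5$. The map $b\mapsto e$ is a diffeomorphism onto $\Sph\setminus\{\hat u\}$ that carries $|u|\md b$ to $B_\alpha\md e$. If $N^{-10}\le|u|\le N$ and $|b|\le1-N^{-10}$, then $b$, $b^+$ and $\log B_\alpha$, as functions of $(u,e)$, have $C^2$ norm at most $N^C$ on a ball of radius $N^{-C}$.
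\end{lemma}

\begin{proof}
In the unit ball $\ddot y=2\alpha y/|y|^3$. The orbit is symmetric about the conserved vector $\dot y\times(y\times\dot y)+2\alpha\hat y$. At the entry point $b-\sqrt{1-|b|^2}\,\hat u$, this vector equals $|u|^2+2\alpha$ times \eqref{eq:normal}. Hence
\[
|b|^2=\frac{k^2(1-S)}{k^2+(1-k^2)S},\qquad
b=\frac{k\,(e-(e\cdot\hat u)\hat u)}{2\sqrt{S(k^2+(1-k^2)S)}} .
\]
The first formula and $\mathrm de=4\pi\md S$ give \eqref{eq:B}. Put $p=y\cdot\dot y$ and $W=|u|^2+4\alpha$. Conservation of energy and angular momentum gives
\[
\dot p=W-\frac{2\alpha}{|y|}\ge\frac W2,\qquad W|y|=2\alpha+\sqrt{4\alpha^2+W(p^2+|b|^2|u|^2)} .
\]
The duration of the encounter is $\int\mathrm dp/\dot p$ over $|p|\le|u|\sqrt{1-|b|^2}$. All the bounds follow from these formulas, since $S\ge N^{-C}$ in the stated range.
\end{proof}

\subsection{Lines and sources}

We multiply lengths and times by $\eps^2$. The torus then has side $\ell=\eps^2$, the range is $r=\eps^3$, and $t_0$ becomes $1/N$. Note that $r^2=\ell^3$. Set
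\[
K=N^{1+2\kappa},\quad \Delta=N^{-7/4},\quad \eta=N^{-10},\quad \theta=N^{-C_1},\quad \Lambda=\theta^{-10},\quad \eps_1=\eps^{1/10}.
\]
The large constant $C_1$ is fixed in Section~\ref{sec:shadow}. We then take $A_0$ so large that every positive power of $\eps$ appearing below is negligible against every power of $\Lambda$ appearing below. Let $t_{\max}$ be the first point of $\Delta\Z$ after $N^{\kappa-1}$.

A \emph{line} $L$ is a path $x_L(t)=x_L(0)+tv_L$ on the torus. A \emph{passage} of two lines with relative velocity $u$ is a time at which their relative position has a lift $rb$ with $b\perp u$ and $|b|\le2$. It is a \emph{hit} if $|b|<1$.

A \emph{source} with data $\beta=(t_\beta,x^+,x^-,V,\rho,e)$ emits the two \emph{sibling} lines
\[
x^\pm+(t-t_\beta)(V\pm\rho\omega),\qquad \omega=\frac{e+\theta\xi}{|e+\theta\xi|}.
\]
Here $\xi$ is random, with a fixed smooth density supported in the unit ball. The density of $\omega$ has derivatives of order $j$ bounded by $C_j\theta^{-2-j}$.

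The \emph{line process} starts with sources $n=1,\dots,N$. Source $n$ has time $t_n=n-N-1$, a uniform point $x^+$, $\rho=1$, a fixed $e$, and $V+e$ distributed according to $f_0$. These choices are independent. Only its $+$ line is used, and these $N$ lines are \emph{living} at time $0$.

At the next hit of two living lines, at time $t_n$, they \emph{collide}: both die and a new source $n$ is created. Its data are
\[
V=\tfrac12(v+w),\qquad \rho=\tfrac12|u|,\qquad x^\pm=X_n\pm\tfrac12rb^+ ,
\]
where $X_n$ is the midpoint of the dying lines, and $e,b^+$ come from Lemma~\ref{lem:scat}. The new lines inherit the two particle labels. We disregard their passage along the lift $rb^++2\rho(t-t_n)\omega$, which belongs to the encounter just completed. Ties are broken by labels. The process stops at time $t_{\max}$, or when there are $K$ sources.

The independent variables $\xi$ are indexed by a particle and the number of its collisions so far, and a collision uses the variable of the smaller label. Thus the data of source $n$ are known before its variable $\xi_n$ is drawn. We write $\E_n$ for expectation over $\xi_n$ alone. Momentum and energy are conserved.

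\section{Equidistribution estimates}\label{sec:equi}

In this section sources satisfy $|t_\beta|,|V|,\rho,\rho^{-1}\le\Lambda$, and fixed lines have speed at most $\Lambda$. We write $X\lesssim Y$ for $X\le\Lambda^CY$.

Let $\chi$ be supported in $\{|y|\le4\}$. Let $\phi$ be supported in times $t\le2$ that are at least $1/\Lambda$ later than the sources involved. Assume that their derivatives of order $j$ are bounded by $C_j\Lambda^{j+1}$. Since $r^2=\ell^3$, Poisson summation gives
\begin{equation}\label{eq:H}
H:=\frac1r\int\phi(t)\,\chi\Big(\frac{x_L(t)-x_{L'}(t)}r\Big)\md t
=\sum_{q\in(2\pi/\ell)\Z^3}\hat\chi(rq)\int\phi(t)\,e^{iq\cdot(x_L(t)-x_{L'}(t))}\md t .
\end{equation}
The term $q=0$ is $\bar H=\int\chi\int\phi$.

Our bounds for sums over $|q|\le Q/r$ are polynomial in $Q$, and $\hat\chi$ decays rapidly. We may therefore restrict all sums to $|q|\lesssim1/r$. There are $\lesssim\eps^{-3}$ such frequencies. With $\gamma=\eps^{1/5}$, sums over the nonzero ones satisfy
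\begin{equation}\label{eq:sums}
\sum\frac1{|q|}\lesssim1,\qquad \sum\frac1{|q|^2}\lesssim\eps^3,\qquad
\sum_{|q|\le\gamma/r}\frac1{|q|}\lesssim\gamma^2,\qquad
\sum\frac1{|q|\,\jb{q\cdot W+g|q|}}\lesssim\gamma .
\end{equation}
The last bound requires $1\lesssim|W|+|g|\lesssim1$. To prove it, recall that a coordinate of a uniform point of $\Sph$ is uniform. So the set where $|q\cdot W+g|q||\lesssim\gamma^2/r$ has volume $\lesssim\gamma^2r^{-3}$. Since $1/\ell\le\gamma^2/r$, it contains $\lesssim\gamma^2\eps^{-3}$ frequencies. Those with $|q|\ge\gamma/r$ contribute $\lesssim\gamma$, and frequencies outside the set contribute $\lesssim r\gamma^{-2}$.

By stationary phase, $F(\zeta)=\E e^{i\zeta\cdot\omega}$ satisfies
\begin{equation}\label{eq:stat}
|F(\zeta)|\lesssim\jb\zeta^{-1},\qquad
F(\zeta)=\sum_\pm c_\pm(\hat\zeta)\frac{e^{\pm i|\zeta|}}{|\zeta|}+O(\Lambda^C|\zeta|^{-2}),\qquad \|c_\pm\|_{C^1}\lesssim1 .
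\end{equation}

\begin{lemma}\label{lem:one}
Let $L$ be a line of a source, and let $L'$ be a fixed line or the sibling of $L$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $D\ge r$ and $t_\beta+1/\Lambda\le t\le2$, then $\P(|x_L(t)-x_{L'}(t)|\le D)\lesssim(D/\ell)^3$.
\item $|\E H-\bar H|\lesssim\eps^{1/5}$.
\item If $U\ge\eta$ bounds the relative speed, the mean number of passages in an interval $I\subset[t_\beta+2/\Lambda,1]$ is at most $CU(|I|+1/\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The relative position is $y+(t-t_\beta)(W\pm\rho\omega)$, with $\rho$ doubled for siblings. Part (a) reduces by covering to $D=r$, where it follows from the Fourier series and the first bounds in \eqref{eq:sums} and \eqref{eq:stat}. For (b), insert \eqref{eq:stat} in \eqref{eq:H} and integrate by parts in $t$. The term $q\neq0$ is $\lesssim\sum_\pm|q|^{-1}\jb{q\cdot W\pm\rho|q|}^{-1}+|q|^{-2}$, and \eqref{eq:sums} applies. For (c), a passage keeps the lines within $3r$ for a time $r/U$. Apply (b) with $\chi=U$ on $\{|y|\le3\}$.
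\end{proof}

To select impact vectors we fix $u_*\ne0$, let $\Pi$ be the projection on $u_*^\perp$, and take
\begin{equation}\label{eq:chi}
\chi(y)=|u_*|\,g(\Pi y)\,h_0(y\cdot\hat u_*),\qquad\text{so that}\qquad \bar H=|u_*|\int g\int\phi .
\end{equation}
Here $g\ge0$ is supported in the disc of radius $3/2$, and $h_0$ is a smooth probability density on $[-\frac12,\frac12]$. Only passages contribute to $H$. Suppose that $|u-u_*|\le\tau|u_*|$ with $\tau$ small. Then a passage during which $\phi=1$ contributes $1+O(\tau)$ times an average of $g$ over points within $C\tau$ of $\Pi b$.

The next lemma is the source of independence. It uses Guth's theorem \cite{Gu}: for $p>13/4$, the Fourier transform of $A(\omega)\md\omega$ has $L^p(\R^3)$ norm at most $C_p\|A\|_{L^\infty(\Sph)}$.

\begin{lemma}\label{lem:mix}
Let $L,L'$ come from independent sources with directions $\omega,\omega'$. For every bounded measurable $A$,
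\[
\E_{\omega'}\big|\E_\omega\big[A(\omega)(H-\bar H)\big]\big|\lesssim\eps^{3/7}\|A\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $|A|\le1$ and $F_A(\zeta)=\E[A(\omega)e^{i\zeta\cdot\omega}]$. By duality in $\omega'$, \eqref{eq:H} and Cauchy--Schwarz, it suffices to prove that
\begin{equation}\label{eq:L2}
\sum_{q\ne0}\int_{\operatorname{supp}\phi}|F_A(\rho(t-t_\beta)q)|^2\md t\lesssim\eps^{3/7}.
\end{equation}
Guth's theorem gives $\|F_A\|_{7/2}\lesssim1$. Since $F_A$ has spectrum in the unit ball, $|F_A|^{7/2}\le C|F_A|^{7/2}*\jb\cdot^{-10}$.

Consider the $O((M/j)^3)$ frequencies $q=2\pi n/\ell$ with $M\le|n|<2M$ and $\gcd n=j$, where $M\lesssim1/\eps$. They lie on distinct rays, with angles at least $1/(4M^2)$. The segments traced by $\rho(t-t_\beta)q$ are therefore at mutual distance $\gtrsim1/(M\ell)$, hence at least $1$. Each is traversed at speed $\gtrsim M/\ell$. So for these frequencies $\sum\int|F_A|^{7/2}\md t\lesssim\ell/M$. By H\"older's inequality they contribute $\lesssim(M/j)^{9/7}(\ell/M)^{4/7}$ to \eqref{eq:L2}. Summing over $j$ and dyadic $M$ gives $\eps^{-5/7}\ell^{4/7}=\eps^{3/7}$.
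\end{proof}

We also need to know that passages do not come in clusters. Call two sources \emph{separated} if $|t_\beta-t_{\beta'}|\ge1/\Lambda$ and $|V-V'|\ge1/\Lambda$.

\begin{lemma}\label{lem:two}
Consider two independent separated sources. For each of the four pairs formed by a line of each, let $U\ge1$ bound the relative speed, and choose an interval $I\subset[\max(t_\beta,t_{\beta'})+2/\Lambda,1]$ with $U(|I|+1/\Lambda)\le\nu$. Let $h$ be the total number of passages of the pairs in their intervals. Then $\E\,h(h-1)\le C\nu^2+1/\Lambda$.
\end{lemma}

\begin{proof}
Fix two pairs, possibly equal, with signs $(\sigma_1,\sigma_1')$ and $(\sigma_2,\sigma_2')$. As in Lemma~\ref{lem:one}(c), the mean number of couples of distinct passages is at most
\[
\sum_{q,q'}\hat\chi_1(rq)\hat\chi_2(rq')\iint\phi(t,t')\,e^{iq\cdot Y_1(t)+iq'\cdot Y_2(t')}F(\zeta)F'(-\zeta')\md t\md t' .
\]
Here $Y_1,Y_2$ are fixed lines of velocity $V-V'$, and
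\[
\zeta=\rho\big(\sigma_1(t-t_\beta)q+\sigma_2(t'-t_\beta)q'\big),\qquad
\zeta'=\rho'\big(\sigma_1'(t-t_{\beta'})q+\sigma_2'(t'-t_{\beta'})q'\big).
\]
If $\sigma_1\sigma_2\ne\sigma_1'\sigma_2'$, this $2\times2$ system has determinant $\gtrsim1$ in modulus. Otherwise the determinant is $\pm\rho\rho'(t-t')(t_\beta-t_{\beta'})$. In that case we split $\phi$ smoothly into parts with $|t-t'|\ge\tau_0$ and $|t-t'|\le2\tau_0$, where $\tau_0$ is a negative power of $\Lambda$ chosen at the end.

\emph{Step 1. The determinant is $\gtrsim1$.}
The term $q=q'=0$ is at most $C\nu^2$. The other terms with $q=0$ are $\lesssim|q'|^{-2}$ and are negligible. Let $q\ne0$. Then $|\zeta|+|\zeta'|\gtrsim|q|$.

First consider $|\zeta|\le\min(|\zeta'|,2\gamma/r)$, where the integrand is $\lesssim|q|^{-1}\jb\zeta^{-1}$. As $q'$ varies, $\zeta$ runs over a translated cubic lattice of spacing $\gtrsim1/\ell$. Hence $\sum_{q'}\jb\zeta^{-1}\lesssim\gamma^2+\jb{\zeta_0}^{-1}$, where $\zeta_0$ is its point nearest to the origin. One coordinate of the translation moves with $t$ at speed $\gtrsim1/\ell$, so $\int\jb{\zeta_0}^{-1}\mathrm dt\lesssim\ell\log(1/\ell)$. By \eqref{eq:sums} this region contributes $\lesssim\gamma^2$. The same holds with $\zeta,\zeta'$ exchanged.

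Where $|\zeta|,|\zeta'|\ge\gamma/r$, insert the expansion \eqref{eq:stat}. Its remainders contribute $\lesssim r\gamma^{-3}$. There are $\lesssim r^{-2}$ main terms, of size $\lesssim r^2\gamma^{-2}$. Their phases $\Phi$ satisfy
\[
\partial_t\Phi=q\cdot(V-V')\pm\rho\,q\cdot\hat\zeta\pm\rho'q\cdot\hat\zeta',\qquad |\partial_t^2\Phi|\lesssim\frac1{\gamma r}.
\]
The last two summands of $\partial_t\Phi$ are invariant under simultaneous rotations of $q,q'$. Averaging over rotations shows that, for fixed $t,t'$, the set $\{|\partial_t\Phi|\lesssim\gamma^4/r\}$ has relative volume $\lesssim\gamma^4$. The same bound holds for the proportion of frequencies, because $\partial_t\Phi$ varies by $\lesssim1/(\gamma\ell)=\gamma^4/r$ on a lattice cell. This set contributes $\lesssim\gamma^2$. On its complement we integrate by parts in $t$, using smooth cutoffs with derivatives $\lesssim\gamma^{-5}$. The result is $\lesssim r\gamma^{-11}=\eps^{4/5}$.

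\emph{Step 2. The part $|t-t'|\le2\tau_0$.}
The implicit constants in this step do not depend on $\tau_0$. Put $\tau=t'-t$, $s=t-t_\beta$ and $\bar q=\sigma_1q+\sigma_2q'$. Before expanding, we majorize the weight by a smooth function of $t$ times $\mathbf 1_{|\tau|\le2\tau_0}$. We have $\zeta=\rho(s\bar q+\sigma_2\tau q')$, and $\pm\zeta'$ has the same form.

For $\bar q\ne0$ use $|FF'|\lesssim\jb\zeta^{-2}+\jb{\zeta'}^{-2}$; the two summands are treated alike. Fix $t$ and $q'$. The points with $|s\bar q+\sigma_2\tau q'|\ge s/\ell$ contribute $\lesssim\tau_0\eps^3$ after integration in $\tau$. There are $\lesssim\tau_0\ell|q'|$ nonzero $\bar q$ that come closer for some $\tau$. Each contributes $\lesssim|q'|^{-1}\jb{\operatorname{dist}(s\bar q,\R q')}^{-1}$. This is $\lesssim\ell^2$ unless $\bar q$ is parallel to $q'$, which happens for $\lesssim\tau_0j$ of them, where $j=\gcd(\ell q'/2\pi)$. Now $\ell^3|q'|\lesssim\eps^3$ and $\sum_{q'}j/|q'|\lesssim1$. So the total is $\lesssim\tau_0$, as is the term $q=q'=0$.

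There remain the terms with $\bar q=0\ne q$. In them $FF'$ depends only on $\tau$ and is $\lesssim\jb{\tau q}^{-2}$. If the two pairs coincide, distinct passages occur at distinct lattice points, so we may impose $|\tau|\gtrsim\ell$ from the outset. The sum is then $\lesssim\ell^{-1}\sum|q|^{-2}\lesssim\eps$. Otherwise $q'=q$, and the phase has $t$-derivative $2q\cdot(V-V')$. The sum is then $\lesssim\sum|q|^{-1}\jb{q\cdot(V-V')}^{-1}\lesssim\gamma$.

Choosing $\tau_0$ small enough completes the proof.
\end{proof}

\section{Shadowing by Newtonian trajectories}\label{sec:shadow}

\subsection{General position}

The lines \emph{present} at source $n$ are those living just after its creation. For $n\le N$ they are the lines of the sources $m\le n$. Source $n$ \emph{schedules} all passages in $(\max(t_n,-\frac12),1]$ between one of its lines and another line present, whether or not these lines survive until then. Every collision is a scheduled passage. Put $D=\eps^{-1/4}r$ and $d=\eps^{-1/8}r$.

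\begin{lemma}\label{lem:good}
There is an event $\cG$ of probability at least $1-C/N$ on which the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item The living lines satisfy $\sum|v_L|^2\le CN$, and their relative speeds lie in $[1/\Lambda,N]$.
\item No passage scheduled by a source $n$ has $|u|\le\eta$ or $||b|-1|\le\eta$. None lies within $\eta$ of $t_n$, of $\Delta\Z$, or of a passage scheduled by an earlier source.
\item At a collision, every other living line is at distance at least $d$ from the colliding lines.
\item For any data $\beta$, all but $C$ of the sources are separated from $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We expose the sources in order, and bound the probability that a condition fails first at source $n$. At most $N^3$ pairs of lines are involved in total. The energy bound follows from Chebyshev's inequality at time $0$.

\emph{Velocities.}
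We maintain two properties of the living lines:
\begin{itemize}
\item $|v_{L_1}+v_{L_2}-v_{L_3}-v_{L_4}|\ge2/\Lambda$ if $\{L_1,L_2\}\cap\{L_3,L_4\}=\emptyset$, repetitions being allowed;
\item $|v_{L_1}+v_{L_2}-2V_m|\ge2/\Lambda$ for every source $m$ so far, if $L_1\ne L_2$ are not siblings.
\end{itemize}
Since $f_0$ is bounded, they hold at time $0$, and the initial $V_m$ are $1/\Lambda$ apart, except with probability $N^C/\Lambda$. At a collision, a new condition in which $\omega$ has a nonzero coefficient fails with probability at most $C/(\theta^2\eta\Lambda)$. Every other new condition follows from the first property before the collision, because $2V_n$ is the sum of the dying velocities.

Thus distinct values of $V_m$ are $1/\Lambda$ apart, and a value is repeated only when siblings collide again. By Lemma~\ref{lem:one}(c), a recollision compatible with (G2) has conditional probability at most $C\sqrt N\,t_{\max}\le N^{-2/5}$. So we may exclude ten successive recollisions. Moreover, a source schedules at most two collisions, so by (G2) an interval of length $\eta$ contains at most two collision times. This gives (G1) and (G4).

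\emph{Passages before $t_n+2/\Lambda$, for $n>N$.}
The relative velocity has the form $u=W\pm\rho\omega$, with $\rho$ doubled for siblings. We may discard the event $|u\cdot\omega|\le\theta^3$, of probability at most $C\theta/\eta$. The map $(\tau,\omega)\mapsto\tau u$ is at most two-to-one, with Jacobian $\tau^2\rho^2|u\cdot\omega|$. Consider a lattice point at distance $R$ from the relative position at time $t_n$. By (G3), only $d/2\le R\le4N/\Lambda$ is relevant. A passage at this point keeps $\tau u$ in a ball of radius $3r$ for a time $r/N$, with $\tau\ge R/(2N)$. By the area formula, the probability of an early passage is at most
\[
N^C\theta^{-5}\sum\frac{r^2}{R^2}\le N^C\theta^{-5}\Big(\frac{r^2}{d^2}+\frac1\Lambda\Big).
\]

\emph{Later passages.}
By Lemma~\ref{lem:one}(c) and Markov's inequality, we may assume that at most $N^5$ passages are scheduled. The times forbidden in (G2) are then covered by $2N^5$ intervals of length $2\eta$. They cost a total probability $CN^3\cdot N\cdot N^5\eta=C/N$. If $|u|\le2\eta$ for all $\omega$ in the support, any passage has probability at most $C\eta$. Otherwise $|u|>\eta$ on the support, and $u$ is constant up to a relative error $\eta$. Then Lemma~\ref{lem:one}(b) and \eqref{eq:chi}, with $g$ supported in an annulus of width $C\eta$, bound the probability of $||b|-1|\le\eta$ by $CN\eta$. This gives (G2).

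\emph{Three lines.}
We exclude two further events at source $n$:
\begin{enumerate}[label=(\roman*)]
\item three lines present, at least one of them new, are pairwise within $D$ at a time in $[0,1]$ later than $t_n+2/\Lambda$;
\item a new line is within $2d$ of the place of a previously scheduled passage at the time of that passage, this time being later than $t_n+D/(10N)$.
\end{enumerate}
In (i) the lines stay within $3D$ for a time $D/N$. If one line is new, the difference of the other two is a known line, which must be within $CD$ of the origin. If two are new, the same is true of the sum of the new lines minus twice the third. In both cases the known line has speed at least $1/\Lambda$, so these times have measure $\lesssim D/\ell$. By Lemma~\ref{lem:one}(a), event (i) has probability $\lesssim D^{-1}(D/\ell)^4=\eps^{1/4}$. In (ii), a coordinate of the new position has density $\lesssim1/D$, so the probability is $\lesssim d/D=\eps^{1/8}$.

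To deduce (G3), let $L,L'$ collide at $t_n$. Both were emitted before $t_n-\eta$. Let $L''$ be another living line, emitted at $t_m$. If $t_n-t_m>2/\Lambda$, use the exclusion of (i) at time $t_n$. If $t_n-t_m\le D/(10N)$, use it at time $t_m$ for $L$, $L'$ and a line dying in collision $m$. In the remaining case use the exclusion of (ii) at source $m$.
\end{proof}

From now on the process is also stopped when one of these conditions fails.

\subsection{Removing the noise}

\begin{proposition}\label{prop:shadow}
Let $\bar t\in\Delta\Z\cap(0,t_{\max}]$, and let $E\subset\cG$ be an event on which the line process reaches $\bar t$. There is a set of initial data for \eqref{eq:Newton}, of probability at least $\P(E)-C/N$, with the following property. The motion is binary on $[0,\bar t]$ and has the same collisions as some outcome in $E$, with collision times and flight velocities changed by at most $r$.
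\end{proposition}

\begin{proof}
Fix all variables $\xi$ and the positions at time $0$. An outcome is then determined by the vector $\mathbf v\in\R^{3N}$ of initial velocities. The exponents $C$ in this proof do not depend on $C_1$.

\emph{Step 1. A boundary value problem.}
Lift an outcome in $E$ to $\R^3$. Freeze the sequence of partners of each particle, the lattice vectors at the collisions, and the positions $\mathbf x$ at time $\bar t$. Take as unknowns the $(t_n,X_n)$ and the velocities of all lines. Impose conservation of momentum and energy at each collision, and
\[
x_L^{\rm end}-x_L^{\rm start}=T_Lv_L
\]
for each line, where $T_L\ge\eta$ is its lifetime in $[0,\bar t]$. Up to lattice vectors, the endpoints at collision $n$ are $X_n\pm rb/2$ for the dying lines and $X_n\pm rb^+/2$ for the new ones. Here $b,b^+$ are evaluated at $(u,e)$, and $e$ is recovered from the outgoing direction $\omega$ and from $\xi_n$.

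This is a square system $\mathcal F_\xi=0$. By Lemma~\ref{lem:scat}, $\mathcal F_\xi$ is a quadratic map independent of $\xi$, plus $r$ times a map of $C^2$ norm at most $N^C$. Also $\|\mathcal F_\xi-\mathcal F_0\|_{C^1}\le N^C\theta r$.

We claim that the differential of the quadratic map has an inverse of norm at most $N^C$. Denote variations by dots. At each end of a line put $y=\dot X-\dot t\,v_L$, with $y=0$ at times $0$ and $\bar t$. The linear system reads
\[
y_L^{\rm end}-y_L^{\rm start}=T_L\dot v_L+R_L,\qquad
\sum_{\rm in}\dot v-\sum_{\rm out}\dot v=P_n,\qquad
\sum_{\rm in}v\cdot\dot v-\sum_{\rm out}v\cdot\dot v=Q_n .
\]
The conservation laws give $\sum_{\rm in}|y|^2=\sum_{\rm out}|y|^2$ at every collision. Following the Euclidean norm of the $N$ current vectors $y$ in time, we obtain $\max|y|\le\sum_L|T_L\dot v_L+R_L|$. The two incoming vectors at collision $n$ differ by $\dot t_nu$, and $|u|\ge\eta$. Hence $|\dot t_n|+|\dot X_n|\le N^C(|\dot v|+|R|)$. Multiplying the line equations by $\dot v_L$ and summing gives
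\[
\sum_LT_L|\dot v_L|^2=\sum_n(\dot X_n\cdot P_n-\dot t_nQ_n)-\sum_LR_L\cdot\dot v_L .
\]
The claim follows.

By the quantitative inverse function theorem, $\mathcal F_\xi$ and $\mathcal F_0$ are injective on a ball of radius $N^{-C}$, and $\mathcal F_0$ has a zero within $N^C\theta r$ of the given zero of $\mathcal F_\xi$. For $C_1$ large, every line moves by less than $\eta r/4$ on $[-1,2]$.

\emph{Step 2. The new solution is Newtonian.}
At each collision its lines are the exact asymptotes of a two-body orbit. Insert these orbits, each of which lasts at most $4r/|u|\le Cr/\eta$. We check that no other force acts. Suppose that two particles are within $r$ at time $t$.

If one of them has a collision within time $10\Lambda r$ of $t$, then by (G3) the other is its partner, and both are on their two-body orbit. Otherwise both are in free flight, and the original lines are within $(1+\eta/2)r$. By (G1) these lines have a passage with $|b|\le1+\eta/2$ within time $2\Lambda r$ of $t$. By (G2) it is a hit in $(0,\bar t)$, and both lines are living then. So it is a collision, which is a contradiction.

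\emph{Step 3. Change of measure.}
Let $\mathbf v'$ be the new initial velocities. The map $\mathbf v\mapsto\mathbf v'$ is injective. Indeed, the Newtonian motion determines the frozen data, and $\mathcal F_\xi$ has only one zero nearby.

Let $Y$ denote the unknowns other than $\mathbf v$, and now let $\mathbf x$ vary. Then
\[
\Big|\det\frac{\partial\mathbf x}{\partial\mathbf v}\Big|=\frac{|\det D_{(Y,\mathbf v)}\mathcal F_\xi|}{|\det D_{(Y,\mathbf x)}\mathcal F_\xi|}.
\]
Pass from $(\xi,\mathbf v)$ to $(0,\mathbf v')$. By Step 1, the logarithm of the numerator changes by at most $N^C\theta$. The matrix in the denominator is block triangular in chronological order. The block of collision $n$ consists of the conservation laws and the equations of the two dying lines. The conservation laws fix the outgoing $V$ and $\rho$, the sum of the line equations fixes $X_n$, and their difference involves $(t_n,\omega)$ through $rb-t_nu$. So the determinant of the block is a constant times
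\[
r^2|u|^{-1}B_\alpha(u,e)\,|\det(\partial e/\partial\omega)| .
\]
Its logarithm also changes by at most $N^C\theta$. For $C_1$ large, the Jacobian of $\mathbf v\mapsto\mathbf x\mapsto\mathbf v'$ is therefore at least $1-1/N$.

Given $\xi$, the positions at time $0$ are uniform and independent of $\mathbf v$. The density of $\mathbf v$ is a product of translates of $f_0$ by vectors of length at most $2\theta$. Put $\underline f=(f_0-3\theta\operatorname{Lip}f_0)_+$, so that $\int\underline f\ge1-N^{-2}$. Both the density of $\mathbf v$ and $f_0^{\otimes N}(\mathbf v')$ are at least $\underline f^{\otimes N}(\mathbf v)$. The image of $E$ thus has probability at least $\P(E\mid\xi)-2/N$. Choose $\xi$ with $\P(E\mid\xi)\ge\P(E)$.
\end{proof}

\begin{corollary}\label{cor:spread}
With probability at least $1-N^{-1/5}$, at each time in $\Delta\Z\cap(0,t_{\max}]$ reached by the line process, the living lines satisfy
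\begin{equation}\label{eq:spread}
\sum_L|v-v_L|\ge cN\jb v\qquad\text{for all }v\in\R^3 .
\end{equation}
\end{corollary}

\begin{proof}
By the energy bound, it suffices to exclude $\sum_L|v-v_L|\le c_0N$. The velocity vectors of norm at most $N$ with $\sum_i|v-v_i|\le2c_0N$ for some $v$ have volume at most $N^C(Cc_0)^{3N-3}$. By Liouville's theorem, the Newtonian velocities lie in this set at a given time with probability at most $\|f_0\|_\infty^N$ times that volume. This is exponentially small for small $c_0$. Apply Proposition~\ref{prop:shadow} at each of the $O(N^{3/4+\kappa})$ times.
\end{proof}

\section{Collision histories and proof of Theorem~\ref{thm:chaos}}\label{sec:hist}

\subsection{Types and windows}

Set
\[
\delta=N^{-1/100},\qquad \delta_1=\delta^{1/5},\qquad \lambda=c_1\log N,\qquad \vartheta=N^{-3\kappa},\qquad m_0=\lceil N^{1-10\kappa}\rceil .
\]
The constant $c_1$ is small depending on $f_0$, and $\kappa$ is small depending on $c_1$.

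\emph{Slot} $j$ is the time interval $((j-1)\Delta,j\Delta]$. The initial sources are assigned to slot $0$. Partition $\{|v|\le N\}$ into $O(\delta^{-3}\log N)$ cells, each with a center $\bar v$ and diameter at most $\delta\jb{\bar v}$. The \emph{type} of a source consists of its slot and the cells of $V\pm\rho e$. It is known before $\xi$ is drawn, and there are at most $N^{5/6}$ types. For a line $L$, let $\bar v_L$ be the corresponding center and $z_L=\jb{\bar v_L}$. The living lines satisfy $\sum z_L^2\le CN$.

The \emph{window} of a line emitted in slot $j$ consists of the slots $j+2,\dots,j+1+J_L$, where
\[
J_L=\lfloor\lambda/(Nz_L\Delta)\rfloor\ge N^{1/4}.
\]
The line \emph{expires} if it is still living at the end of its window. Two lines are \emph{transverse} if they have different sources and $u_*=\bar v_L-\bar v_{L'}$ satisfies $|u_*|\ge\sqrt\delta\,(z_L+z_{L'})$.

Let $\Psi$ be one of the five functions $0,\pm\vartheta,\pm\vartheta\psi$. For a transverse pair and a slot $j$ in both windows, we choose functionals $H_j^\pm$ of the form \eqref{eq:H}, \eqref{eq:chi}. The weight $0\le\phi\le1$ is supported in the slot, at distance $\eta/4$ from its ends, and equals $1$ at distance $\eta/2$. The profiles $g$ depend only on the cells. We require:
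\begin{itemize}
\item $H_j^-$ is at most the number of hits in the slot;
\item $H_j^+$ is at most $4/3$ times the number of passages in the slot, and a hit at distance $\eta$ or more from $\Delta\Z$ contributes at least $e^\Psi$ to it;
\item the means $p^\pm=\bar H_j^\pm$ satisfy $p^+\ge N^{-2}$ and
\end{itemize}
\begin{equation}\label{eq:p}
\big|p^--\pi\Delta|u_*|\big|+\Big|p^+-\Delta\int e^{\Psi}B_\alpha(u_*,e)\md e\Big|\le\delta_1\Delta(z_L+z_{L'}),
\end{equation}
where $\Psi$ is evaluated at the centers.

Such profiles exist. Indeed $|u-u_*|\le C\sqrt\delta|u_*|$, and where $\Psi$ is not constant, the vector \eqref{eq:normal} has length at least $k\ge cN^{-3\kappa}$. So passing to the centers and moving $b$ by $C\sqrt\delta$ changes $\Psi$ by at most $N^{C\kappa}\delta^{1/4}$. We take a smooth minorant of $\mathbf 1_{|b|<1}$ and a smooth majorant of $e^\Psi\mathbf 1_{|b|<1}$ with these margins.

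For all other pairs and slots put $H_j^\pm=0$ and $p^\pm=0$. Then \eqref{eq:p} holds in common windows for all pairs except siblings. For every pair, $\sum_jp^\pm\le C\lambda/N$.

All these functionals are Lipschitz in the data of the lines, with constant $\eps^{-C}$. A \emph{net} will mean a set of $\eps^{-C}\le\exp(CN^\kappa)$ data, so fine that passing to the nearest point changes each quantity below by less than $\eps$.

\subsection{Regular sources}

A \emph{target} $o$ of source $n$ consists of one of its two lines, a line of an earlier source transverse to it, and a slot in both windows. Write $H_o^\pm$ and $p_o^\pm$ for its functionals and means. Put
\[
G_o=H_o^+\Big/\max\Big(1,\tfrac12\sum_jH_j^+\Big),
\]
where the sum is over the slots of the same pair. The sum of $G_o$ over these slots is at most $2$. For $m<n$, let $H^\pm_{nm}$ be the sum of $H_o^\pm$ over the targets in source $m$, and put
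\[
Y_{nm}=(H^-_{nm}-1)_++(H^+_{nm}-\tfrac43)_+ .
\]
Call $m$ \emph{exceptional} for $n$ if $\E_nY_{nm}^2>N^{-3/2}$, or if
\[
\E_n\big[A\,(H_o^+-p_o^+)\big]>2\eps_1
\]
for some target $o$ in $m$ and some product $A$ of at most three $G_{o'}$ with targets in sources before $m$.

\begin{lemma}\label{lem:exc}
With probability at least $1-C/N$, every source has at most $N^{2/3}$ exceptional sources.
\end{lemma}

\begin{proof}
Replace source $n$ by a test source with a fixed type and fixed data $\beta$, and halve the two thresholds. Expose the sources $m$ in order. We have $Y_{nm}^2\le Ch(h-1)$, where $h$ counts passages in common windows. If $m$ is separated from $\beta$, Lemmas~\ref{lem:two} and~\ref{lem:mix} show that it is exceptional with conditional probability at most $C\lambda^2N^{-1/2}$. The number of such $m$ therefore exceeds $N^{2/3}/2$ with probability at most $\exp(-\sqrt N)$. Take a union bound over the types and over $\beta$ in a net, and use (G4).
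\end{proof}

Let $Z_n$ be the maximum of $Y_{nm}$ over the non-exceptional $m$. Then $\E_nZ_n^2\le KN^{-3/2}\le N^{-2/5}$. For a set $O$ of targets put $G_O=\prod_OG_o$ and $p_O=\prod_Op_o^+$. If $O$ has at most four targets, lying in distinct non-exceptional sources, then removing the latest target repeatedly gives
\begin{equation}\label{eq:four}
\E_nG_O\le p_O+C\eps_1 .
\end{equation}

A \emph{claim} is such a set with at most one target for each line of $n$, all of whose lines are present at $n$. It is \emph{light} if $\E_n[G_OZ_n]\le N^{-1/10}p_O$. The empty claim is light. Source $n$ is \emph{regular} if, for all five choices of $\Psi$,
\begin{itemize}
\item its lines have no hit in a common window with a line of an exceptional source;
\item $Z_n\le1/3$;
\item every claim with $G_O\ge1/2$ is light.
\end{itemize}
A collision is a \emph{defect} if it occurs before the window of one of its lines, or if it occurs in both windows and the lines are not transverse.

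\begin{lemma}\label{lem:defects}
With probability at least $1-N^{-1/1000}$, the number of defects and irregular sources is at most $N^{1-1/400}$.
\end{lemma}

\begin{proof}
Suppose that $n$ has at most $N^{2/3}$ exceptional sources. By Lemma~\ref{lem:one}(c), the first condition fails with conditional probability at most $C\lambda N^{-1/3}$. The second fails with probability at most $CN^{-2/5}$.

For the third, let $\Sigma$ be the sum of $G_o$ over the targets whose lines are present and lie in non-exceptional sources. Their means add up to at most $C\lambda$, and each source contributes at most $8$ to $\Sigma$. So \eqref{eq:four} gives $\E_n\Sigma^4\le C\lambda^4$. Summing over the claims that are not light,
\[
\sum\E_nG_O\le2\sum p_O\le2N^{1/10}\,\E_n\big[Z_n(1+\Sigma)^2\big]\le C\lambda^2N^{-1/10}.
\]
Thus $n$ is irregular with conditional probability at most $N^{-1/11}$.

A defect of the first kind occurs within $2\Delta$ of the source that scheduled it. By (G2) and Lemma~\ref{lem:one}(c), a source schedules on average at most $CN^{3/2}\Delta+C\lambda\sqrt\delta$ defects. Conclude by Markov's inequality.
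\end{proof}

\subsection{The probability of a history}

Fix a slot $j_*$. Let $\cC(j_*)$ be the event that $\cG$ and the conclusions of Corollary~\ref{cor:spread} and Lemmas~\ref{lem:exc} and~\ref{lem:defects} hold, and that by the end of slot $j_*-1$ there are at most $K/2$ sources and fewer than $m_0$ expired lines. One slot contains at most $N/2$ collisions that are not defects. So on this event the process reaches the end of slot $j_*$, and we observe it until then.

We \emph{delete} the lines of irregular sources. We also delete a line that dies before expiring, if its collision is a defect, or if its partner has expired or has an irregular source. At most $2m_0$ lines are deleted. The others are \emph{kept}. A kept line either expires, or survives slot $j_*$, or collides with a transverse kept line inside both windows.

Label each source by its type and its rank within that type. The \emph{history} consists of
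\begin{enumerate}[label=(\roman*)]
\item the number of sources of each type, and the set of deleted lines;
\item for each $j\le j_*$, the set $M_j$ of pairs of kept lines that collide in slot $j$, inside both windows.
\end{enumerate}
Since $K/m_0\le N^{12\kappa}$, there are at most $\exp(30\kappa m_0\log N)$ choices for (i). Let $\cA_j$ be the set of kept lines whose window contains $j$ and which do not appear in $M_1,\dots,M_{j-1}$. These lines are living at the start of slot $j$. Let $P_j^\pm$ be the sum of $p^\pm$ over the pairs in $\cA_j$. Write $\sum_M$ for a sum over the collisions in (ii).

\begin{proposition}\label{prop:hist}
For each history $\mathsf h$ that occurs on $\cC(j_*)$,
\[
\E\Big[\mathbf 1_{\cC(j_*)}\mathbf 1_{\mathsf h}\,e^{\sum_M\Psi}\Big]\le\exp\big(N^{1-1/50}\big)\prod_{j\le j_*}\Big(e^{-P_j^-}\prod_{M_j}p^+\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1. One factor for each source.}
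For two labels $n,m$, let $\Gamma_{nm}$ be the sum of $H_j^-(L,L')$ over lines $L$ of $n$, lines $L'$ of $m$, and slots $j\le j_*$ such that both lines belong to $\cA_j$ and neither appears in $M_j$. Let $\bar\Gamma_{nm}$ be the sum of the corresponding means. It depends only on $\mathsf h$. The energy bound gives
\begin{equation}\label{eq:Gamma}
\bar\Gamma_{nm}\le\frac{C\lambda}N,\qquad \sum_m\bar\Gamma_{nm}\le C_2\lambda,\qquad
\sum_{\{n,m\}}\bar\Gamma_{nm}\ge\sum_jP_j^--CKN^{3/2}\Delta .
\end{equation}
We fix $c_1$ so that $e^{C_2\lambda}\le N^{1/20}$.

Write $m<n$ if $m$ is created before $n$. This order is random, but the label of each source is known before its variable $\xi$ is drawn. Let $O_n$ be the set of targets with which $\mathsf h$ matches the lines of $n$. Let $\mathbf 1_n$ indicate that the label of $n$ occurs in $\mathsf h$, that $O_n$ is a light claim, and that $n$ has at most $N^{2/3}$ exceptional sources. This is also known before $\xi_n$ is drawn. Put
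\[
\mathcal X_n=\mathbf 1_n\,G_{O_n}\prod_{m<n}(1-\Gamma_{nm})_+,\qquad
\bar{\mathcal X}_n=p_{O_n}\exp\Big(-\sum_{m<n}\bar\Gamma_{nm}\Big)\ge N^{-5}.
\]

On the event in the proposition, every $\Gamma_{nm}$ vanishes. If $O_n\ne\emptyset$, then $n$ is regular. Its targets then lie in non-exceptional sources, where $H^+_{nm}\le5/3<2e^{-\vartheta}$. So these sources are distinct, $G_o=H_o^+\ge e^\Psi$, and $O_n$ is a light claim. Hence, on this event,
\begin{equation}\label{eq:prod}
e^{\sum_M\Psi}\le\prod_n\mathcal X_n .
\end{equation}

\emph{Step 2. Exponential weights.}
The data of source $n$ and of its partners depend on earlier randomness, so we control all possibilities at once. A \emph{scenario} for label $n$ consists of data $\beta$ of its type, a subset of its matched lines, and a partner line for each member of that subset. We take all of these from a net. A scenario defines $G_O$ as a function of $\omega$. As the actual sources $m$ are created, it also defines
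\[
A_m(\omega)=G_O\prod_{m'<m}(1-\Gamma_{nm'})_+\in[0,4].
\]
Call $m$ \emph{bad} for the scenario if $\E_\omega[A_m(\Gamma_{nm}-\bar\Gamma_{nm})]<-\eps_1$. Because $\mathsf h$ is fixed, $A_m$ is known before $\xi_m$ is drawn. By Lemma~\ref{lem:mix}, $m$ is bad with conditional probability at most $\eps_1$.

Give each scenario the weight $\exp(\sqrt N\sum\bar\Gamma_{nm})$, summing over the bad sources so far. Call $m$ \emph{wild} if, for some $n$, the scenarios for which it is bad carry more than a fraction $\sqrt{\eps_1}$ of the current total weight for $n$. By Markov's inequality, this has conditional probability at most $K\sqrt{\eps_1}$.

A source that is not wild multiplies the total weight by at most $1+2\sqrt{\eps_1}$. A wild one multiplies it by at most $\exp(\sqrt N\,\bar\Gamma_{nm})$. The initial total weight is at most $\exp(CN^\kappa)$. Therefore, in every scenario,
\begin{equation}\label{eq:bad}
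\sum_{m<n,\ m\text{ bad}}\bar\Gamma_{nm}\le N^{-1/4}+W_n,\qquad W_n:=\sum_{m<n,\ m\text{ wild}}\bar\Gamma_{nm}.
\end{equation}

\emph{Step 3. The mean of one factor.}
Assume $\mathbf 1_n=1$, and take the scenario nearest to the actual data. We use $(1-\Gamma)_+=1-\Gamma+(\Gamma-1)_+$. If $m$ is neither bad nor exceptional, then for the actual data
\[
\E_n\big[A_m(1-\Gamma_{nm})_+\big]\le(1-\bar\Gamma_{nm})\,\E_nA_m+2\eps_1+\E_n\big[A_m(\Gamma_{nm}-1)_+\big].
\]
For the other $m$, the left side is at most $\E_nA_m$. For each $\omega$, at most one of the terms $A_m(\Gamma_{nm}-1)_+$ is nonzero, because the product vanishes afterwards. Their sum over non-exceptional $m$ is thus at most $G_{O_n}Z_n$, whose mean is at most $N^{-1/10}p_{O_n}$. Iterating, and using \eqref{eq:four}, \eqref{eq:Gamma} and \eqref{eq:bad}, we obtain
\[
\E_n\mathcal X_n\le\bar{\mathcal X}_n\exp\big(CN^{-1/20}+W_n\big).
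\]

\emph{Step 4. Multiplication.}
Let
\[
R_n=\frac{\mathcal X_n}{\bar{\mathcal X}_n}\exp\big(-CN^{-1/20}-W_n+C_2\lambda\,\mathbf 1_{n\text{ wild}}\big).
\]
Since $R_n\le N^6$, Steps 2 and 3 give $\E_nR_n\le1+N^6K\sqrt{\eps_1}$. So $\E\prod_nR_n\le2$. By \eqref{eq:Gamma}, $\sum_nW_n$ is at most $C_2\lambda$ times the number of wild sources. Hence
\[
\E\prod_n\big(\mathcal X_n/\bar{\mathcal X}_n\big)\le2\exp(CKN^{-1/20}).
\]
When the history is $\mathsf h$, the product $\prod_n\bar{\mathcal X}_n$ does not depend on the order of creation. The proposition follows from \eqref{eq:prod} and the last bound in \eqref{eq:Gamma}.
\end{proof}

\subsection{Summation over histories}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Given $\cA_j$, we have $\sum_{M_j}\prod_{M_j}p^+\le e^{P_j^+}$. Sum Proposition~\ref{prop:hist} over $M_{j_*},\dots,M_1$ in this order, and then over the choices (i). This gives
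\begin{equation}\label{eq:exp}
\E\Big[\mathbf 1_{\cC(j_*)}\exp\Big(\sum_M\Psi-\sum_j(P_j^+-P_j^-)\Big)\Big]\le\exp(31\kappa m_0\log N).
\end{equation}

\emph{Step 1. The law of large numbers.}
Take $\Psi=\pm\vartheta\psi$, and use Markov's inequality, \eqref{eq:p} and $e^\Psi-1\le\Psi+\vartheta^2$. Outside an event of probability $2e^{-m_0}$, we get on $\cC(j_*)$
\[
\Big|\sum_M\psi-\sum_j\Delta\sum_{\text{pairs in }\cA_j}\int\psi B_\alpha\md e\Big|
\le C\big(\vartheta+\delta_1/\vartheta\big)N^{1+\kappa}+\frac{m_0\log N}\vartheta\le CN^{1-2\kappa}.
\]
We now restore what was omitted. At most $3m_0$ collisions are missing from $\sum_M$. At any time, at most $3m_0$ living lines are deleted or expired, and they have $\sum z_L\le C\sqrt{m_0N}$. They change the second sum by at most $CN^{1-4\kappa}$. Every other line is miscounted during at most three slots, at a total cost $CKN^{3/2}\Delta$. Replacing centers by velocities costs $C\delta_1N^{1+\kappa}$. Thus
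\begin{equation}\label{eq:LLN}
\Big|\sum_{\text{collisions before }j_*\Delta}\psi-\int_0^{j_*\Delta}\sum_{\text{living pairs}}\int\psi B_\alpha\md e\md t\Big|\le CN^{1-2\kappa}.
\end{equation}
The same holds for $\psi=1$. In particular, by the end of slot $j_*$ there are at most $CN^{1+\kappa}<K/2$ sources.

\emph{Step 2. Few lines expire.}
Take $\Psi=0$, so that $\sum_j(P_j^+-P_j^-)\le C\delta_1N^{1+\kappa}\le m_0$. Suppose that $\cC(j_*)$ holds and that $m_0$ lines have expired by the end of slot $j_*$. An expired line is deleted only if its source is irregular. So there is a set $\mathcal E$ of $\lceil m_0/2\rceil$ kept expired lines. There are at most $\exp(30\kappa m_0\log N)$ choices for it.

No $M_j$ meets $\mathcal E$. We may therefore sum only over matchings that avoid $\mathcal E$, which gains the factor
\[
\exp\Big(-\frac12\sum_{L\in\mathcal E}\ \sum_{j\text{ in the window of }L}\ \sum_{L'\in\cA_j}p^+(L,L')\Big).
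\]
For all but $K/m_0\le J_L/2$ slots $j$, at most $m_0$ sources are created in slot $j-1$. Then $\cA_j$ contains all but $5m_0$ of the lines living at the start of slot $j$. By \eqref{eq:spread} and \eqref{eq:p}, the innermost sum is then at least $c\Delta Nz_L$. So the factor is at most $e^{-c\lambda m_0}$, and the event has probability at most
\[
\exp\big((62\kappa-cc_1)m_0\log N\big)\le e^{-m_0},
\]
provided $\kappa$ is small compared with $cc_1$.

\emph{Step 3. Conclusion.}
Steps 1 and 2 show that $\cC(j_*)$ implies $\cC(j_*+1)$, outside an event of probability $5e^{-m_0}$. Hence, with probability at least $1-2N^{-1/1000}$, the event $\cG$ holds, the process reaches $t_{\max}$, and \eqref{eq:LLN} holds for $\psi$ and for $1$ at the end of every slot. Each slot then contains at most $CN^{1-2\kappa}$ collisions, so the estimate extends to all times. Proposition~\ref{prop:shadow} transfers it to the Newtonian motion, whose encounters last a total time at most $CKr/\eta$. By (G2), at most two encounters overlap in time. Divide by $N$ and return to the original units.
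\end{proof}

\section{The Landau limit and proof of the main theorem}\label{sec:Landau}

We now assume the hypotheses of Theorem~\ref{thm:main}, which imply that $f_0$ satisfies those of Theorem~\ref{thm:chaos}. The exponent $\kappa_0$ is a small multiple of $\kappa$. Write $\mu_t=\mu^N_{tt_*}$ and $\tilde B=B_\alpha/(2\pi\alpha^2\log(1/\alpha))$. Define
\[
\langle Q(\mu),\varphi\rangle=\frac12\iiint[\varphi]\,\tilde B\md e\,\mu(\mathrm dv)\mu(\mathrm dw),\qquad
[\varphi]=\varphi(v')+\varphi(w')-\varphi(v)-\varphi(w).
\]
Note that $\int\tilde B\md e\le\alpha^{-2}|u|$. Let $\|\cdot\|_*$ be the norm dual to $W^{1,\infty}$.

\begin{lemma}\label{lem:approx}
With probability tending to one, the motion is binary up to time $(T+1)t_*$, and
\[
\|\mu_0-f_0\|_*+\big|\langle\mu_0-f_0,|v|^2\rangle\big|+\sup_{t\le T+1}\Big\|\mu_t-\mu_0-\int_0^tQ(\mu_s)\md s\Big\|_*\le N^{-\kappa/40}.
\]
\end{lemma}

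\begin{proof}
Put $n=N^{\kappa/20}$, and let $\varphi$ range over the $O(n^6)$ hat functions of mesh $1/n$ on $\{|v|\le2n\}$. Let $\chi$ be a cutoff in $|v|^2+|w|^2$ that equals $1$ below $N^{2\kappa}/2$ and vanishes above $N^{2\kappa}$. Apply Theorem~\ref{thm:chaos} to $1-\chi$ and to each $\chi[\varphi]/4$. By the energy bound, the weak equation for each $\varphi$ holds up to $C_T\alpha^{-2}N^{-\kappa}$.

A function in the unit ball of $W^{1,\infty}$ differs from its interpolant by at most $C/n+C\mathbf 1_{|v|\ge n}$. By the energy bound, this difference contributes at most $C_T\alpha^{-2}/n$. The total error is thus $C_T\alpha^{-2}(n^6N^{-\kappa}+1/n)$. The initial terms are handled by the same interpolation and Chebyshev's inequality.
\end{proof}

Put $\tn=\nabla_v-\nabla_w$ and $F_t=f_t\otimes f_t$. An \emph{H-solution} \cite{Vi} is a weakly continuous curve of densities that conserves mass, momentum and energy, and satisfies
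\begin{gather}
\int f_t\log f_t+\frac12\int_0^t\iint\frac{|a^{1/2}\tn F_s|^2}{F_s}\le\int f_0\log f_0,\label{eq:ent}\\
\langle f_t-f_0,\varphi\rangle=-\frac12\int_0^t\iint\big(\nabla\varphi(v)-\nabla\varphi(w)\big)\cdot a\tn F_s\qquad(\varphi\in C_c^\infty).\label{eq:weak}
\end{gather}

\begin{proposition}\label{prop:H}
Every sequence of outcomes satisfying Lemma~\ref{lem:approx} has a subsequence along which $\mu_t$ converges in $W_2$, uniformly on $[0,T]$, to an H-solution with datum $f_0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Regularization.}
Let $\varrho=N^{-\kappa/160}$, let $\mathsf G$ be the centered Gaussian of variance $\varrho^2$, and let $\mathsf m=c\jb v^{-6}$ have mass one. Put
\[
g_t=\frac{1-\varrho}\varrho\int_t^{t+\varrho}\mu_s*\mathsf G\md s+\varrho\,\mathsf m .
\]
Parametrize collisions by the normal $n$ of the reflection $u\mapsto|u|e$. For fixed $n$, the collision is an orthogonal map of $\R^6$, so it preserves $\mathsf G\otimes\mathsf G$. In this parametrization the kernel is $2|\hat u\cdot n|\tilde B$, with $S=(\hat u\cdot n)^2$. When $u$ moves by $y$, its $L^1(\mathrm dn)$ variation is at most
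\[
\alpha^{-C}\min\big(|y|\,(\jb u+|y|)^C,\ \jb u+|y|\big).
\]
With the energy bound, this gives $\|Q(\mu_s)*\mathsf G-Q(\mu_s*\mathsf G)\|_1\le\alpha^{-C}\varrho^c$.

By Lemma~\ref{lem:approx}, $\|\mu_s*\mathsf G-g_t\|_1\le C\alpha^{-2}\varrho$ for $s\in[t,t+\varrho]$. For densities of bounded energy, $\|Q(g)-Q(\tilde g)\|_1\le C\alpha^{-2}\|g-\tilde g\|_1^{1/2}$. If $\kappa_0$ is small enough, we conclude that
\[
\sup_{t\le T}\|\partial_tg_t-Q(g_t)\|_1+\|g_0-f_0*\mathsf G\|_1\le N^{-c}.
\]

\emph{Step 2. The H-theorem.}
Both of these errors have first absolute moment at most $N$, and $|\log g_t|\le C\log(N\jb v)$. Their integrals against $\log g_t$ therefore tend to zero. By convexity, $\int g_0\log g_0\le\int f_0\log f_0+o(1)$. Write $G=g\otimes g$, and $G'$ for its value after collision. Since $\frac14(G'-G)\log(G'/G)\ge(\sqrt{G'}-\sqrt G)^2$,
\begin{equation}\label{eq:Hthm}
\int g_t\log g_t+\mathcal D_t\le\int f_0\log f_0+o(1),\qquad
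\mathcal D_t=\int_0^t\iiint\tilde B\,(\sqrt{G'}-\sqrt G)^2 .
\end{equation}
By the energy bound, $\mathcal D_T\le C$.

\emph{Step 3. Compactness.}
From \eqref{eq:B} we compute
\begin{equation}\label{eq:graze}
\int S\tilde B\md e\le\frac{C\log(2\jb u)}{|u|^3},\qquad
\int S\tilde B\md e\to\frac4{|u|^3},\qquad \int S^{3/2}\tilde B\md e\to0 .
\end{equation}
The limits are locally uniform in $u\ne0$. For $\varphi\in C_c^\infty$ we have $|[\varphi]|\le C_\varphi\min(|u|,|u|^2)\sqrt S$. Hence
\begin{equation}\label{eq:CS}
\langle Q(g),\varphi\rangle=-\frac14\iiint\tilde B\,(G'-G)[\varphi],\qquad
\int[\varphi]^2\tilde B\md e\le C_\varphi\min(|u|,|u|^{-1/2}).
\end{equation}
By Cauchy--Schwarz, $\langle g_t,\varphi\rangle$ is uniformly $\frac12$-H\"older in $t$. Along a subsequence, $g_t$ and $\mu_t$ converge weakly, uniformly in $t$, to a continuous curve $f_t$ starting from $f_0$. By \eqref{eq:Hthm} each $f_t$ is a density. Mass and momentum pass to the limit.

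\emph{Step 4. Dissipation.}
Let $X(s,v,w)\in\R^3$ be smooth and compactly supported away from $v=w$. Put $\Theta=\frac12(X+X')\cdot(v'-v)$, which changes sign when the collision is reversed. We have $(\sqrt{G'}-\sqrt G)^2\ge G(1-e^\Theta)+G'(1-e^{-\Theta})$. By symmetry, Taylor's formula and \eqref{eq:graze},
\[
\mathcal D_t\ge2\int_0^t\iiint\tilde B\,G\,(1-e^\Theta)\longrightarrow-2\int_0^t\iint F\big(\tn\cdot(aX)+X\cdot aX\big).
\]
The supremum of the limit over $X$ is the dissipation in \eqref{eq:ent}. With \eqref{eq:Hthm} and lower semicontinuity of the entropy, this proves \eqref{eq:ent}.

\emph{Step 5. The equation.}
Insert in \eqref{eq:CS} a smooth cutoff in $|u|$ that equals $1$ on $[1/R,R]$ and has compact support in $(0,\infty)$. It is invariant under collisions. By Cauchy--Schwarz, the time-integrated error is $O(R^{-1/4})$, uniformly in $N$. On the support of the cutoff, \eqref{eq:graze} gives
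\[
\int[\varphi]\tilde B\md e\longrightarrow4|u|^{-3}\Delta_{\Sph}\big(\varphi(v)+\varphi(w)\big)=\tn\cdot a\big(\nabla\varphi(v)-\nabla\varphi(w)\big)
\]
uniformly, where $\Delta_{\Sph}$ acts on $\hat u$. Let $N\to\infty$ and integrate by parts. The cutoff is annihilated by $a\tn$. Letting $R\to\infty$ with the help of \eqref{eq:ent} gives \eqref{eq:weak}.

Now take $\varphi=|v|^2\chi(v/R)$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. Then $|a^{1/2}(\nabla\varphi(v)-\nabla\varphi(w))|^2$ is at most $C|u|$, and it vanishes when $|v|,|w|\le R$. Letting $R\to\infty$ in \eqref{eq:weak} shows that $f$ conserves energy. Since $\mathcal U\ge0$, we have $\langle\mu_t,|v|^2\rangle\le\langle\mu_0,|v|^2\rangle$, and the right side tends to $\langle f_t,|v|^2\rangle$. So the uniform weak convergence also holds in $W_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use \cite[Theorem~1.2]{Ta2}. It assumes that $f_0$ lies between two positive multiples of one Maxwellian, and that for some $\nu\in(0,1)$ the $C^\nu$ seminorm of $\nabla^2\log f_0$ on the ball of radius $R$ grows polynomially in $R$. It gives a global classical solution, and a relative entropy bound which implies that every H-solution with datum $f_0$ coincides with it. Our $f_0$ satisfies these assumptions.

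If the convergence failed, we could choose, for infinitely many $N$, an outcome satisfying Lemma~\ref{lem:approx} with $\sup_{t\le T}W_2(\mu_t,f_t)$ bounded away from zero. This contradicts Proposition~\ref{prop:H} and uniqueness.
\end{proof}

\section{Discussion: the role of dilution}

For a fixed pair of particles, the periodicity of the torus creates the same memory as in the periodic Lorentz gas \cite{MS}. Here each particle has $N-1$ possible partners and changes its velocity long before this memory matters. Lemma~\ref{lem:two} is the quantitative form of this fact.

The condition $\eps\le N^{-A_0}$ is used in two ways. It lets one small random angle spread a line over the torus. It also excludes every degenerate encounter, so that Proposition~\ref{prop:shadow} applies to the whole trajectory. At Boltzmann--Grad density, degenerate and multiple encounters do occur, and our argument does not say how to shadow through them. Reaching polynomially many mean free times at that density, away from equilibrium, is left open here.

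\end{document}
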